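\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\tr}{\mathrm{tr}}

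\begin{document}

\title{On the rationality loci of real families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth projective family of geometrically rational real varieties, parametrized by an interval, whose fibers are rational for $t\geq 0$ and not stably rational for $t<0$. More generally, we show that every closed semi-algebraic set is the rationality locus of a smooth projective family. The proofs combine degree $4$ unramified cohomology with Nori's connectivity theorem.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\cX\to U$ be a smooth projective morphism of smooth connected varieties over a field $k$. Its \textit{rationality locus} is the set of those $t\in U(k)$ for which the fiber $X_t$ is $k$-rational. When $k=\C$, the general shape of this set is known:
\begin{enumerate}[label=(\roman*)]
\item it is a countable union of closed subvarieties, by de Fernex--Fusi \cite{dFF} and Kontsevich--Tschinkel \cite{KT};
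\item it may be dense and have empty interior, by Hassett--Pirutka--Tschinkel \cite{HPT}, whose rational fibers lie over Hodge loci.
\end{enumerate}
In particular, a complex rationality locus with an interior point is all of $U(\C)$.

When $k=\R$ and the fibers are $\C$-rational, rationality often changes as the parameter crosses a singular fiber, because the topology changes. The question is what happens inside a connected component of $U(\R)$. Rationality is constant there for surfaces, by Comessatti \cite{Co}, and for intersections of two quadrics in $\P^5_\R$ or $\P^6_\R$, by \cite{HT,HKT}. One may expect jumps along Hodge loci in general, but such jumps do not affect very general fibers.

The work of Benoist and Pirutka \cite{BP} points to subtler behavior. It concerns the threefolds
\begin{equation}
\label{eqBP}
z_1^2+z_2^2+z_3^2=u\cdot p(u)
\end{equation}
of Colliot-Th\'el\`ene and Pirutka \cite{CTP}, where $p$ is a positive polynomial. These have connected real loci and escape the intermediate Jacobian obstructions of \cite{BW,HT}. Yet it is shown in \cite{BP} that some of them are not stably rational over the field of real Puiseux series. That argument, like the one of \cite{CTPS}, needs a parameter infinitely close to a singular fiber, and yields no example over $\R$. This raises the following problem. Can a $\C$-rational variety over $\R$ itself fail to be rational for a reason that neither its equivariant topology nor its Hodge classes can see?

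\vspace{1em}

We show that it can, by means of higher-dimensional analogues of (\ref{eqBP}). Fix a sufficiently large odd integer $d$. Let $a_1,a_2\in\R[x_1,\dots,x_6]$ have degree $d$, let $b_1,b_2\in\R[x_1,\dots,x_6]$ have degree $d-1$, and assume that all their coefficients are algebraically independent over $\Q$. Set $q_t:=x_1^2+\dots+x_6^2+t$ and consider the equation
\begin{equation}
\label{eqmain}
z_1^2+\dots+z_8^2=(1-x_1)\cdot p_t,\qquad p_t:=(a_1^2+q_tb_1^2)(a_2^2+q_tb_2^2).
\end{equation}
The polynomial $p_t$ is nonnegative for $|t|$ small, because $a_1$ and $a_2$ do not vanish at the origin. Our first result is that rationality is lost at $t=0$, although no fiber degenerates.

\begin{thm}[Theorem \ref{th1}]
\label{th1intro}
For $|t|$ small, the varieties (\ref{eqmain}) have birational models $X_t$ that form a smooth projective family. The variety $X_t$ is $\R$-rational if $t\geq0$, and is not stably $\R$-rational if $t<0$.
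\end{thm}

All the $X_t$ are $\C$-rational and $\R$-unirational, with connected real locus. If $t'<0<t$ are very general, there is a diffeomorphism $X_{t}(\C)\simeq X_{t'}(\C)$ that commutes with complex conjugation and matches the Hodge classes on all powers of the two varieties. No criterion based on these data can therefore decide rationality or stable rationality over $\R$, even for very general members of a family.

\vspace{1em}

Our second result shows that the walls and chambers that arise in this way can be prescribed at will.

\begin{thm}[Theorem \ref{th2}]
\label{th2intro}
Let $\Sigma\subset\R^n$ be a closed semi-algebraic set. There exist a Zariski open subset $U\subset\A^n_\R$ with $U(\R)=\R^n$ and a smooth projective morphism $\cX\to U$ with geometrically rational fibers whose rationality locus is $\Sigma$. The fibers over $\R^n\setminus\Sigma$ are not stably $\R$-rational.
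\end{thm}

In both theorems, the obstruction is an unramified cohomology class of degree $4$, of the kind introduced by Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. The difficulty is to prove that it is nonzero. This reduces to a statement about the quadrics
\begin{equation}
\label{eqQ}
Q_t:=\{tx_0^2+x_1^2+\dots+x_7^2=0\}\subset\P^7
\end{equation}
and their hypersurface sections. Let $\cG$ be the affine space over $\Q$ of forms $g=a+x_7b$ of degree $d$, where $a$ and $b$ only involve $x_0,\dots,x_6$. Its points are identified with the sections of $\cO_{Q_t}(d)$, for every $t$. We set $T_{t,g}:=Q_t\cap\{g=0\}$.

A general $g$ does not vanish at the vertex of the cone $Q_0$. The fivefolds $T_{t,g}$ are then smooth and without real points for $|t|$ small. If $t\geq 0$, equation (\ref{eqQ}) shows that $-1$ is a sum of seven squares in $\R(T_{t,g})$, and hence of four by Pfister's theorem. This fails on the other side.

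\begin{thm}[Theorem \ref{th3}]
\label{th3intro}
If $t<0$ and the coefficients of $g\in\cG(\R)$ are algebraically independent over $\Q(t)$, then $-1$ is not a sum of four squares in $\R(T_{t,g})$.
\end{thm}

Here is what changes at $t=0$. Complex conjugation preserves the two families of $3$-planes of $Q_t$ when $t>0$ and exchanges them when $t<0$. The cohomology of $T_{t,g}$ does not distinguish the two families, but its algebraic cycles do, as Griffiths discovered \cite{Gr}. Nori's connectivity theorem \cite{No} attaches a class in $H^6(Q_t(\C),\Q)$ to every codimension $3$ cycle on $(T_{t,g})_\C$, and we check that this class is integral (Theorem \ref{thint}). For $t<0$, conjugation-invariant cycle classes consequently have even degree. An expression of $-1$ as a sum of four squares would produce one of odd degree, by a variant of Rost's degree formula \cite{Me1}.

The closest precedent for Theorem \ref{th3intro} is Colliot-Th\'el\`ene's use of the Noether--Lefschetz theorem to study sums of squares on real surfaces \cite{CT} (see also \cite{Be2}). There the relevant cycles are divisors, which are governed by Hodge classes. Our proof of integrality borrows from Griffiths--Harris \cite{GH} the use of monodromy to constrain degrees, and from Bloch--Esnault \cite{BE} and Schoen \cite{Sc} the idea of deducing nondivisibility from a bound on coniveau. We obtain the bound we need from vanishing tori.

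We do not decide the rationality of the threefolds (\ref{eqBP}) over $\R$. Our smallest examples have dimension $13$ and transcendental coefficients, and we do not know the least dimension in which Theorem \ref{th1intro} has an analogue.

Theorems \ref{th1intro} and \ref{th2intro} are deduced from Theorem \ref{th3} in Sections \ref{sec1} and \ref{sec2}. Sections \ref{sec3} and \ref{sec4} establish Theorem \ref{th3}. Throughout, $d$ is odd and at least equal to the absolute constant $d_0$ of Theorem \ref{thNori}.

\section{Degree $4$ unramified cohomology}
\label{sec1}

This section is devoted to Theorem \ref{th1intro}.

\subsection{A wall in a smooth family}

A smooth projective real variety $X$ is \textit{universally $\CH_0$-trivial} if $\deg:\CH_0(X_F)\to\Z$ is bijective for every field $F\supset\R$. This property holds if $X$ is stably $\R$-rational. It implies that the unramified cohomology groups $H^i_{\nr}(\R(X)/\R,\Z/2)$ are reduced to $H^i(\R,\Z/2)$ (see \cite[Theorem 2.11]{Me2}).

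\begin{thm}
\label{th1}
There exist $\epsilon>0$, a Zariski open subset $U\subset\A^1_\R$ containing $(-\epsilon,\epsilon)$, and a smooth projective morphism $\cX\to U$ such that the following hold for $|t|<\epsilon$.
\begin{enumerate}[label=(\roman*)]
\item The fiber $X_t$ is birational to (\ref{eqmain}). It is $\C$-rational and $\R$-unirational, and $X_t(\R)$ is connected.
\item If $t\geq0$, then $X_t$ is $\R$-rational.
\item If $t<0$, then $X_t$ is not universally $\CH_0$-trivial.
\end{enumerate}
\end{thm}

The tools developed in the next two paragraphs will serve again in Section \ref{sec2}.

\subsection{Sums of eight squares}
\label{parsquares}

Let $F$ be a field containing $\R$. We write $(f)\in H^1(F,\Z/2)$ for the class of $f\in F^*$, and we set $\omega:=(-1)$. We use three facts about the Pfister form $\varphi:=z_1^2+\dots+z_8^2$.
\begin{enumerate}[label=(\alph*)]
\item The nonzero values of $\varphi$ form a group, and $f\varphi\simeq\varphi$ for any such value $f$ \cite[Chapter X, \S1]{Lam}.
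\item The class $\omega^3$ vanishes if and only if $\varphi$ is isotropic, if and only if $-1$ is a sum of four squares. The class $\omega^3\cdot(f)$ vanishes if and only if $f$ is a sum of eight squares (\cite[Corollary 3.3]{EL} and \cite[Corollary 7.4]{Voe}).
\item If $F'$ is the function field of the quadric $\{\varphi=f\}$, the kernel of the map $H^4(F,\Z/2)\to H^4(F',\Z/2)$ is generated by $\omega^3\cdot(f)$ \cite[Theorem 2.1]{OVV}.
\end{enumerate}

By a \textit{complete field}, we mean an extension of $\R$ that is complete for a discrete valuation $v$ trivial on $\R$.

\begin{prop}
\label{propnr}
Let $K=\R(u,u_1,\dots,u_n)$ be a purely transcendental extension of $\R$ and let $p\in K^*$ be a sum of squares. Let $X$ be a smooth projective real variety birational to $\{\varphi=u\cdot p\}$.
\begin{enumerate}[label=(\roman*)]
\item If $\omega^3\cdot(p)=0$ over $K$, then $X$ is $\R$-rational.
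\item Assume that $\omega^3\cdot(p)$ is nonzero over $K$, but vanishes over every complete field $L\supset K$ with $v(u)\neq0$. Then $X$ is not universally $\CH_0$-trivial.
\end{enumerate}
\end{prop}

\begin{proof}
In case (i), facts (a) and (b) show that $X$ is birational to $\{\varphi=u\}$, and one can solve this equation for $u$.

In case (ii), consider $\alpha:=\omega^3\cdot(p)=\omega^3\cdot(u)\in H^4(\R(X),\Z/2)$. Let $v$ be a discrete valuation of $\R(X)$ trivial on $\R$. If $v(u)=0$, the second expression shows that the residue of $\alpha$ at $v$ is zero. If $v(u)\neq0$, the first shows that $\alpha$ dies in the completion. Hence $\alpha$ is unramified.

Suppose that $\alpha$ comes from $H^4(\R,\Z/2)=\{0,\omega^4\}$. Then $\omega^3\cdot(p)$ or $\omega^3\cdot(-p)$ vanishes over $\R(X)$. By (c), one of the four classes $\omega^3\cdot(\pm p)$, $\omega^3\cdot(\pm u)$ vanishes over $K$. But $\omega^3\cdot(p)\neq0$ by hypothesis, and none of $-p$, $u$, $-u$ is a sum of squares in $K$. This contradicts (b).
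\end{proof}

The hypotheses of (ii) will be checked with the help of two simple lemmas.

\begin{lem}
\label{lemlocal}
Let $L$ be a complete field, let $x_1\in L$ be such that $v(1-x_1)\neq0$, and let $t>-1$ be real. Then $x_1^2+t$ is a nonzero square in $L$.
\end{lem}

\begin{proof}
If $v(1-x_1)>0$, then $x_1^2+t$ reduces to the positive real number $1+t$. Otherwise $v(x_1)<0$, and $1+t/x_1^2$ reduces to $1$. Hensel's lemma applies in both cases.
\end{proof}

\begin{lem}
\label{lemindep}
Consider finitely many tuples of real numbers that are jointly algebraically independent over $\Q$. For any $t\in\R$, at most one of these tuples is algebraically dependent over $\Q(t)$.
\end{lem}

\begin{proof}
If the tuple $c$ is dependent over $\Q(t)$, then $t$ is algebraic over $\Q(c)$. The other tuples are independent over $\Q(c)$, and hence over $\Q(c,t)$.
\end{proof}

\subsection{Smooth models}

We need a way to see that the node of $Q_0$ has no effect on the varieties that we construct.

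\begin{Def}
\label{defindep}
Let $t:Z\to\A^r$ be a smooth morphism of varieties over $\Q$. A finite collection of divisors and finite covers of $Z$ is \textit{independent of $t$} at $z\in Z$ if there exist a smooth morphism $Z'\to Z$ whose image contains $z$, a smooth variety $N$, and a smooth morphism $Z'\to N\times\A^r$ over $\A^r$, such that the pull-back of the collection to $Z'$ comes from $N$.
\end{Def}

\begin{prop}
\label{propmodel}
Let $Y$ be a smooth projective geometrically connected variety over $\Q$, and let $M$ be an open subset of an affine space over $\Q$. Let $D\subset Y\times M\times\A^r$ be an effective divisor that is independent of $t$ at all points of $Y\times M\times\{0\}$, and let $f$ be an invertible function on its complement. Let $m\in M(\R)$ have algebraically independent coordinates.

Then there exist a Zariski neighborhood $U\subset\A^r_\R$ of $0$ and a smooth projective morphism $\cX\to U$ whose fiber over any point $t$ is birational to the quadric bundle $\{\varphi=f(\cdot,m,t)\}$ over $Y$.
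\end{prop}

\begin{proof}
Apply functorial principalization \cite[Theorem 3.35]{Ko} to $D$. We obtain a projective morphism $\widetilde Z\to Y\times M\times\A^r$, which is an isomorphism away from $D$, such that $\widetilde Z$ is smooth and the reduced preimage $E$ of $D$ has simple normal crossings. Call strata the intersections of components of $E$, including $\widetilde Z$ itself.

As the construction commutes with smooth morphisms, Definition \ref{defindep} shows that the strata are smooth over $\A^r$ along $\{t=0\}$. Their fibers over $t=0$ are thus smooth varieties, and so are smooth over the generic point $\eta$ of $M$. It follows that the strata are smooth over $M\times\A^r$ above $(\eta,0)$, and hence above a neighborhood of this point, by properness. Since $m$ maps to $\eta$, base change by $t\mapsto(m,t)$ yields a smooth projective morphism $\cY\to U$ with a relative simple normal crossings divisor, outside of which $f$ is invertible. Its fibers are birational to $Y$.

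Write $\mathrm{div}(f)=\Delta+2E'$ on $\cY$, with $\Delta$ reduced and effective. Blowing up the intersection of two components of $\Delta$ preserves the above properties and separates these components. It adds no component to $\Delta$, as $f$ has even order along the exceptional divisor. We may therefore assume that $\Delta$ is smooth over $U$. View $f$ as a section of $\cL^{\otimes2}$ with divisor $\Delta$, where $\cL:=\cO_{\cY}(-E')$. Let $\cX$ be the hypersurface $\{z_1^2+\dots+z_8^2=fz_0^2\}$ in the bundle of lines in $\cO_{\cY}\oplus\cL^{\oplus8}$. It is smooth over $U$ by the Jacobian criterion.
\end{proof}

\begin{lem}
\label{lemtransverse}
Consider a point $(x_0,\dots,x_n,t)\in\A^{n+2}$ with $t=0$ and $(x_1,\dots,x_n)\neq0$. The functions $t$ and $q:=tx_0^2+x_1^2+\dots+x_n^2$, together with those among $x_0$ and $x_0-x_1$ that vanish at this point, have independent differentials there.
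\end{lem}

\begin{proof}
Modulo $dt$, one has $dq=2\sum_{i\geq1}x_i\,dx_i$. This settles the case where $x_i\neq0$ for some $i\geq2$. Otherwise $x_1\neq0$, so at most one of the two linear forms vanishes, and its differential involves $dx_0$.
\end{proof}

\subsection{Crossing the wall}

\begin{proof}[Proof of Theorem \ref{th1}]
Homogenize with a variable $x_0$, and set $g_k:=a_k+x_7b_k$ and $F_k:=a_k^2+qb_k^2$. Let $o:=[1:0:\dots:0]\in Y:=\P^6$, and let $M\subset\cG^2$ be the open subset where $a_1(o)a_2(o)\neq0$. We claim that the divisor
$$D:=\{x_0(x_0-x_1)F_1F_2=0\}\subset Y\times M\times\A^1$$
is independent of $t$ along $\{t=0\}$. It does not meet $\{o\}\times M\times\{0\}$. At any other point, pass to the punctured affine cone over $Y$. Near this point, $D$ is defined by a polynomial in the functions $q$, $a_k(x)$, $b_k(x)$ and the vanishing linear forms of Lemma \ref{lemtransverse}. These functions and $t$ define a smooth morphism to an affine space, by that lemma and because the $a_k(x)$ and $b_k(x)$ are independent linear forms on $\cG^2$ for fixed $x\neq0$. This proves the claim.

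Proposition \ref{propmodel} now provides $\cX\to U$. Choose $\epsilon<1$ so that $(-\epsilon,\epsilon)\subset U(\R)$, and so that $p_t$ is nonnegative and $F_1$, $F_2$ are not proportional for $|t|<\epsilon$. We apply Proposition \ref{propnr} with $K=\R(x_1,\dots,x_6)$, $u=1-x_1$ and $p=p_t$.

If $t\geq0$, each $F_k$ is visibly a sum of eight squares, and (ii) follows.

Assume that $t<0$. If $L\supset K$ is a complete field with $v(u)\neq0$, each $F_k$ is a sum of seven squares in $L$ by Lemma \ref{lemlocal}, so $\omega^3\cdot(p_t)$ vanishes over $L$. By Lemma \ref{lemindep}, there is a $k$ such that the coefficients of $g_k$ are algebraically independent over $\Q(t)$. The variety $T:=T_{t,g_k}$ is then smooth and connected of degree $2d$. As $x_7=-a_k/b_k$ on $T$, forgetting $x_7$ maps $T$ birationally onto a hypersurface of degree $2d$, which must be $\{F_k=0\}$. Thus $F_k$ is an irreducible factor of multiplicity one of $p_t$. The residue of $\omega^3\cdot(p_t)$ along it is $\omega^3\in H^3(\R(T),\Z/2)$, which is nonzero by Theorem \ref{th3}. This proves (iii).

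It remains to complete the proof of (i). The variety $X_t$ is $\C$-rational because $\varphi$ is isotropic over $\C$. Its real locus is diffeomorphic to that of the rational variety $X_0$, and hence is connected. Finally, substitute $x_1=-1-s^2$. Then $1-x_1$ and $x_1^2+t$ are positive polynomials in $s$, hence sums of two squares. By (a), the right-hand side of (\ref{eqmain}) becomes a sum of eight squares in $\R(s,x_2,\dots,x_6)$. So $X_t$ is dominated by an $\R$-rational variety.
\end{proof}

\begin{rem}
(i) Parallel transport along $(-\epsilon,\epsilon)$ commutes with complex conjugation. Outside a countable set of values of $t$, all Hodge classes on the powers of $X_t$ remain Hodge on nearby fibers. This justifies the assertion made after Theorem \ref{th1intro}.

(ii) For $|t|<\epsilon$, the proof shows that the nonnegative polynomial $p_t$ is a sum of eight squares in $\R(x_1,\dots,x_6)$ exactly when $t\geq0$. The classical lower bound for the number of squares needed in $n$ variables is $n+2$ (see \cite[Introduction]{Be1}), so it falls just short of what we use.
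\end{rem}

\section{Semi-algebraic rationality loci}
\label{sec2}

We now turn to Theorem \ref{th2intro}.

\begin{thm}
\label{th2}
Let $\Sigma\subset\R^n$ be a closed semi-algebraic set. There exist a Zariski open subset $U\subset\A^n_\R$ with $U(\R)=\R^n$ and a smooth projective morphism $\cX\to U$ with geometrically rational fibers, such that the fibers over $\Sigma$ are $\R$-rational and the fibers over $\R^n\setminus\Sigma$ are not universally $\CH_0$-trivial.
\end{thm}

Intersections of rationality loci can be realized by taking products. The next proposition takes care of unions.

\begin{prop}
\label{propunion}
Fix $r\geq1$. There exist $\epsilon>0$, a Zariski open subset $U\subset\A^r_\R$ containing $(-\epsilon,\epsilon)^r$, and a smooth projective morphism $\cX\to U$ with geometrically rational fibers, with the following property. For $t\in(-\epsilon,\epsilon)^r$, the fiber $X_t$ is $\R$-rational if some $t_j$ is nonnegative, and is not universally $\CH_0$-trivial otherwise.
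\end{prop}

\begin{proof}
\textit{Step 1: the equation.} Let $\cG^\circ\subset\cG$ be the dense open subset defined by the following two conditions. First, $g$ does not vanish at $[0:\dots:0:1:\pm\sqrt{-1}]$. The projection $T_{t,g}\to\P^5$ given by $[x_0:\dots:x_5]$ is then finite and flat of degree $2d$ for all $t$. Second, for $t=0$, its fiber over $o:=[1:0:\dots:0]$ is \'etale. This fiber is cut out by $g$ on a pair of lines.

Set $\Pi:=(\P^5)^r$, with coordinates $x_i^{(j)}$, and $\cM:=\cO_\Pi(2d,\dots,2d)$. Let $\Theta$ be the space of forms of multidegree $(2d,\dots,2d)$ on $(\P^7)^r$. Given $g_1,\dots,g_r\in\cG^\circ$, we get a finite flat cover $\prod_jT_{t_j,g_j}\to\Pi$. The space $\Theta$ surjects onto the sections of $\cM$ on each of its fibers, since a subscheme of length $2d$ of $\P^7$ imposes independent conditions on forms of degree $2d$. For $\theta\in\Theta$, the characteristic polynomial of $\theta$ on this cover defines a divisor in the total space of $\cM$.

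Let $Y\to\Pi$ be the $\P^1$-bundle obtained by adding a section at infinity $Y_\infty$ to this total space. Let $M:=((\cG^\circ)^r\times\Theta)^{r+1}$, with points $(g_{k1},\dots,g_{kr},\theta_k)_{0\leq k\leq r}$. We obtain $r+1$ covers $T^{(k)}:=\prod_jT_{t_j,g_{kj}}$ of $\Pi$, and divisors $D_k\subset Y\times M\times\A^r$. On the chart where all the $x_0^{(j)}$ equal $1$, with fiber coordinate $w$, the divisor $D_k$ is defined by the norm $P_k$ of $w-\theta_k$. We set
$$u:=1-x_1^{(1)},\qquad p:=P_0\cdots P_r,\qquad f:=u\cdot p.$$
The function $f$ is invertible away from
$$D:=Y_\infty+\sum_{j}\{x_0^{(j)}(x_0^{(j)}-x_1^{(j)})=0\}+\sum_kD_k.$$

\textit{Step 2: the divisor $D$ is independent of $t$ along $\{t=0\}$.} We first work on $\P^5\times(\cG^\circ)^{r+1}\times\A^1$, with the collection formed by the hyperplanes $\{x_0=0\}$ and $\{x_0=x_1\}$ and the $r+1$ covers $T_{t,g}$. Near a point above $o$ with $t=0$, the hyperplanes are absent and the covers split \'etale locally. At any other point with $t=0$, pass to the punctured affine cone over $\P^5$. Each cover is defined there by
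$$x_6^2+x_7^2+q=a+x_7b=0,$$
where $q=tx_0^2+x_1^2+\dots+x_5^2$. The coefficients of $a$ and $b$ as polynomials in $x_6$ are independent linear forms in $g$, for fixed $(x_0,\dots,x_5)\neq0$. Together with the functions of Lemma \ref{lemtransverse}, they define a smooth morphism as in Definition \ref{defindep}.

Take the product over $j$ of these local descriptions. Near any point of the form $t=0$ in $\Pi\times(\cG^\circ)^{r(r+1)}\times\A^r$, we get a smooth morphism $Z'\to N\times\A^r$ such that the hyperplanes and the covers $T^{(k)}$ come from $N$. We may assume that $\cM$ is trivial on $Z'$. Let $N'\to N$ be the vector bundle whose sections are the $(r+1)$-tuples of functions on these covers. By the surjectivity noted in Step 1, evaluation of the $\theta_k$ gives a smooth morphism
$$Z'\times\Theta^{r+1}\times\P^1\to N'\times\P^1\times\A^r.$$
The divisor $D$ comes from $N'\times\P^1$, as required.

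Fix $m\in M(\R)$ with algebraically independent coordinates, and let $\cX\to U$ be given by Proposition \ref{propmodel}. Its fibers are geometrically rational.

\textit{Step 3: the fibers.} Let $K:=\R(Y)=\R(\Pi)(w)$. For $t=0$, the monic polynomial $p\in\R(\Pi)[w]$ is separable, as one sees above $(o,\dots,o)$. Moreover, the $T^{(k)}$ have no real points, since the only real point of $Q_0$ is its vertex. Choose $\epsilon<1$ so that $(-\epsilon,\epsilon)^r\subset U(\R)$ and both properties persist on this cube, and let $t$ belong to it.

Let $E_k$ be the algebra obtained from $T^{(k)}\to\Pi$ by base change to $K$. It is \'etale and generated by $\theta_k$, because $P_k$ is separable. None of its factors can be ordered, so the norm $P_k$ of $w-\theta_k\in E_k$ is a sum of squares in $K$. By the projection formula, $\omega^3\cdot(P_k)$ vanishes over an extension $L$ of $K$ as soon as $\varphi$ is isotropic over all the factors of $E_k\otimes_KL$. In $E_k$, one has
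\begin{equation}
\label{eqrel}
t_j+(x_1^{(j)})^2+\dots+(x_7^{(j)})^2=0\quad\textrm{for }1\leq j\leq r.
\end{equation}

If some $t_j$ is nonnegative, (\ref{eqrel}) shows that $\omega^3\cdot(p)=0$ over $K$, and $X_t$ is $\R$-rational by Proposition \ref{propnr} (i).

Assume that all the $t_j$ are negative. By Lemma \ref{lemlocal} and (\ref{eqrel}) for $j=1$, the class $\omega^3\cdot(p)$ vanishes over every complete field $L\supset K$ with $v(u)\neq0$. By Lemma \ref{lemindep}, for each $j$ there is at most one $k$ such that the coefficients of $g_{kj}$ are dependent over $\Q(t_j)$. As there are $r+1$ values of $k$, Theorem \ref{th3} applies to one of the $T^{(k)}$. For this $k$, the polynomial $P_k$ is a simple irreducible factor of $p$ with residue field $\R(T^{(k)})$, and the residue of $\omega^3\cdot(p)$ at it is $\omega^3\neq0$. We conclude by Proposition \ref{propnr} (ii).
\end{proof}

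\begin{proof}[Proof of Theorem \ref{th2}]
By the finiteness theorem \cite[Theorem 2.7.2]{BCR}, the open set $\R^n\setminus\Sigma$ is a finite union of sets of the form $\{f_1<0,\dots,f_r<0\}$, where the $f_j$ are polynomials. For each of these sets, pull back the family of Proposition \ref{propunion} by $t_j=\epsilon f_j/(1+f_j^2)$. The resulting families are defined over a common Zariski neighborhood $U$ of $\R^n$. Let $\cX\to U$ be their fiber product.

Over a point of $\Sigma$, all the factors are $\R$-rational. Over any other point of $\R^n$, one factor is not universally $\CH_0$-trivial. All the factors have real points, being real deformations of rational varieties. So this factor is a retract of the product, which is not universally $\CH_0$-trivial either.
\end{proof}

\section{Cycles on hypersurface sections of a quadric}
\label{sec3}

In this section, all varieties are complex, and we use singular cohomology. Let $Q\subset\P^7$ be a smooth quadric with hyperplane class $h$. It has no odd cohomology, and $H^{2i}(Q,\Q)=\Q h^i$ for $i\neq3$. The classes $\Lambda_+$ and $\Lambda_-$ of the two families of $3$-planes form a basis of $H^6(Q,\Z)$, and $h^3=\Lambda_++\Lambda_-$.

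Let $S\subset H^0(Q,\cO_Q(d))$ be the open set of sections that define smooth hypersurfaces. For a morphism $B\to S$, we denote by $T_B\subset Q\times B$ the induced family of fivefolds, and by $T_b$ its fibers.

\subsection{Nori's theorem}

We use the following case of \cite[Theorem 4]{No} (see also \cite[Theorem 8.1]{Voi}).

\begin{thm}[Nori]
\label{thNori}
There is an integer $d_0\geq6$ such that, for $d\geq d_0$ and for any smooth morphism $B\to S$, the restriction map $H^i(Q\times B,\Q)\to H^i(T_B,\Q)$ is bijective for $i\leq9$.
\end{thm}

Assume that $B$ is connected and smooth over $S$. A class $y\in H^6(T_B,\Z)$ then determines a class in $H^6(Q\times B,\Q)$. We let $\lambda(y)\in H^6(Q,\Q)$ be its K\"unneth component in $H^6(Q,\Q)\otimes H^0(B,\Q)$. The goal of this section is the following theorem.

\begin{thm}
\label{thint}
If $y\in H^6(T_B,\Z)$ is the class of an algebraic cycle, then $\lambda(y)$ belongs to $H^6(Q,\Z)$.
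\end{thm}

\subsection{Monodromy}

Fix $s\in S$ and set $H:=H_5(T_s,\Z)$. This is a free abelian group with a unimodular intersection form. It is nonzero because $T_s$ carries a holomorphic $5$-form.

Choose a Lefschetz pencil through $s$, with thimbles $\Delta_i\in H_6(Q,T_s;\Z)$, vanishing cycles $\delta_i=\partial\Delta_i\in H$ and local monodromies $\mu_i\in\pi_1(S,s)$. We refer to \cite{La} for the following facts. The thimbles generate $H_6(Q,T_s;\Z)$: the quotient by their span embeds in $H_4(T_s,A;\Z)$, where $A$ is the base locus, and this group vanishes by the hyperplane theorem. Since $H_5(Q,\Z)=0$, the map $\partial$ is onto, so the $\delta_i$ generate $H$. They are conjugate under $\pi_1(S,s)$ up to sign, and hence primitive. Finally, $\mu_i(c)=c\pm(c\cdot\delta_i)\delta_i$ for $c\in H$.

\begin{lem}
\label{lemmono}
(i) The $\pi_1(S,s)$-orbit of a primitive element of $H$ generates $H$.

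(ii) The group $H^6(Q,T_s;\Q/\Z)$ has no nonzero $\pi_1(S,s)$-invariant element.
\end{lem}

\begin{proof}
Let $\ell$ be a prime. A nonzero invariant subspace of $H/\ell$ pairs nontrivially with some $\delta_i$. It therefore contains $\delta_i$, hence all the vanishing cycles, and equals $H/\ell$. This implies (i).

To prove (ii), fix $i$ and choose $c\in H_6(Q,T_s;\Z)$ with $\partial c\cdot\delta_i=1$. The monodromy of the pair $(Q,T_s)$ around a nodal fiber is the identity outside a small ball $\mathbb B$ centered at the node. So $\mu_i(c)-c$ comes from $H_6(\mathbb B,\mathbb B\cap T_s;\Z)=\Z\Delta_i$. Its boundary is $\pm\delta_i$, whence $\mu_i(c)-c=\pm\Delta_i$. An invariant homomorphism $H_6(Q,T_s;\Z)\to\Q/\Z$ thus kills all the thimbles.
\end{proof}

Lemma \ref{lemmono} remains true if $S$ is replaced by a Zariski neighborhood $S^\circ$ of $s$, as $\pi_1(S^\circ,s)\to\pi_1(S,s)$ is onto.

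\subsection{Vanishing tori}

The following proposition is the heart of the proof of Theorem \ref{thint}.

\begin{prop}
\label{proptori}
Let $B$ be a connected finite \'etale cover of a dense open subset $S^\circ\subset S$. Let $\alpha\in H^5(T_B,\Q/\Z)$ be a class whose Bockstein in $H^6(T_B,\Z)$ is the class of an algebraic cycle. Then $\alpha|_{T_b}=0$ for all $b\in B$.
\end{prop}

\begin{proof}
It suffices to treat one point $b$, so we may shrink $S^\circ$. Let $Y\subset T_B$ be the support of the cycle, which has pure codimension $3$, and set $V:=T_B\setminus Y$. We may assume that $Y$ contains no fiber $T_b$. We will find $s\in S^\circ$ and a primitive class $\tau\in H_5(T_s,\Z)$ on which $\alpha|_{T_b}$ vanishes for all $b$ above $s$. As these classes $\alpha|_{T_b}$ are permuted by $\pi_1(S^\circ,s)$, Lemma \ref{lemmono} (i) will then show that they are zero.

\textit{Step 1: weights.} The Bockstein of $\alpha$ vanishes on $V$, so $\alpha|_V$ lifts to a class $\tilde\alpha\in H^5(V,\Q)$. In the exact sequence of mixed Hodge structures
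$$H^5(T_B,\Q)\to H^5(V,\Q)\to H^6_Y(T_B,\Q),$$
the last term is a sum of copies of $\Q(-3)$. By strictness, $\tilde\alpha=\alpha_1+\alpha_2$, where $\alpha_1\in W_6H^5(V,\Q)$ and $\alpha_2$ comes from $T_B$. By Theorem \ref{thNori}, and since $H^5(Q,\Q)=0$, the class $\alpha_2$ vanishes on the fibers of $V\to B$.

We will use the following consequence of the description of the weight filtration as a Leray filtration \cite[\S3.2]{De}. If $j:Z^\circ\hookrightarrow Z$ is the complement of a normal crossings divisor in a smooth proper variety, then $W_9H^5(Z^\circ,\Q)$ is the kernel of $H^5(Z^\circ,\Q)\to H^0(Z,R^5j_*\Q)$. In particular, classes of weight at most $9$ vanish on the intersection of $Z^\circ$ with a small polydisc around any point of $Z$.

\textit{Step 2: a polydisc.} Choose coordinates so that $Q$ has affine equation $x_1^2+\dots+x_7^2=1$. Its real points form the sphere $\mathbb S^6$. View sections of $\cO_Q(d)$ as polynomials of degree $\leq d$. The real ones that are positive on $\mathbb S^6$ are Zariski dense, so we can pick such a $g$ in $S^\circ$. Set $e:=x_1\cdots x_6$. The functions
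$$y_1:=x_1,\ \dots,\ y_5:=x_5,\ y_6:=x_6/g$$
define an \'etale morphism $Q'\to\A^6$ on an affine neighborhood $Q'$ of the point $o:=(0,\dots,0,1)$. A general point $x\in Q'$ lies on $T_{\psi(x)}$, where
$$\psi(x):=g-(y_1(x)\cdots y_6(x))^{-1}e.$$
The map $x\mapsto(x,\psi(x))$ is birational onto the total space of the family over the curve $S^\circ\cap(g+\C e)$. There is thus a nonzero $f\in\cO(Q')$, divisible by $y_1\cdots y_6$, such that $\psi$ maps $Q^\circ:=\{f\neq0\}$ to $S^\circ$, and $Q^\circ\times_{S^\circ}B$ maps to $V$.

Principalize by a smooth toric modification of $\A^6$ the ideal generated by the monomials that occur in the Taylor expansion of $f$ at $o$, and choose a maximal affine toric chart. This gives a birational monomial map $\A^6\to\A^6$, $w\mapsto y$, fixing the origin, which turns $f$ into a monomial times a unit. Set $Z:=Q'\times_{\A^6}\A^6$, and let $Z^\circ\subset Z$ be the preimage of $Q^\circ$. The intersection of $Z^\circ$ with a small polydisc around $z:=(o,0)$ is a punctured polydisc $P=\{0<|w_j|<\rho\}$.

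After replacing the $w_j$ by suitable roots, we may assume that the finite \'etale cover $\widetilde Z^\circ:=Z^\circ\times_{S^\circ}B$ of $Z^\circ$ is trivial over $P$. The normalization of $Z$ in $\widetilde Z^\circ$ is then \'etale over $Z$ above $z$. Compactify it and resolve singularities away from the points above $z$. Since $\widetilde Z^\circ$ maps to $V$, Step 1 shows that $\alpha_1$ vanishes on $P\times_{S^\circ}B$.

\textit{Step 3: a torus.} For $\rho'<\rho$ small, the torus $\{|w_j|=\rho'\}\subset P$ is a finite cover of a torus $\{|y_i|=r_i\}$ contained in a coordinate polydisc around $o$. Let $\tau$ be the $5$-dimensional subtorus of the latter on which $y_1\cdots y_6=r_1\cdots r_6$. The map $\psi$ is constant on $\tau$, with value
$$s:=g-(r_1\cdots r_6)^{-1}e\in S^\circ.$$
So $\tau\subset T_s$. For any $b$ above $s$, the torus $\tau\times\{b\}$ lies in $V$, and a finite cover of it lifts to $P\times_{S^\circ}B$. Both $\alpha_1$ and $\alpha_2$ therefore vanish on its fundamental class, and so does $\alpha$.

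It remains to see that the class of $\tau$ is primitive. The section $s$ is real, and $T_s(\R)$ is a regular level set in $\mathbb S^6$, hence a closed orientable $5$-manifold. None of the $y_i$ vanishes on it, because $g>0$. The subset $\Gamma\subset T_s(\R)$ where all the $y_i$ are positive is thus a union of connected components. It meets $\tau$ only at the point where $y_i=r_i$ for all $i$. The intersection is transverse, since the tangent space of $\Gamma$ is real and that of $\tau$ is imaginary. Hence $\Gamma\cdot\tau=\pm1$.
\end{proof}

\subsection{Integrality}

\begin{proof}[Proof of Theorem \ref{thint}]
The class $\lambda:=\lambda(y)$ does not change if we pull back $y$ to another connected variety over $B$ that is smooth over $S$. As smooth morphisms have \'etale local sections, we may assume that $B$ is a finite \'etale Galois cover of a dense open subset $S^\circ\subset S$.

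In $H^6(T_B,\Q)$, write $y=\lambda+h^2c_1+hc_2+c_3$ with $c_i\in H^{2i}(B,\Q)$. Let $\pi:T_B\to B$ be the projection. Since $T_B$ has class $d\cdot h$ in $Q\times B$, one has $\pi_*(y\cdot h^{2+i})=2d\,c_i$. The $c_i$ are therefore supported on proper closed subsets. After shrinking $S^\circ$, we have $y=\lambda$ in $H^6(T_B,\Q)$.

Let $\cK\subset\Q_{Q\times B}$ be the subsheaf of sections that take integer values on $T_B$. It fits into exact sequences
\begin{gather}
\label{eqK1}
0\to\cK\to\Q_{Q\times B}\oplus\Z_{T_B}\to\Q_{T_B}\to0,\\
\label{eqK2}
0\to\cK\to\Q_{Q\times B}\to(\Q/\Z)_{T_B}\to0.
\end{gather}
By (\ref{eqK1}), the pair $(\lambda,y)$ lifts to a class $\xi\in H^6(Q\times B,\cK)$. Let $\gamma\in\Gal(B/S^\circ)$. The class $\gamma^*\xi-\xi$ maps to zero in $H^6(Q\times B,\Q)$. By (\ref{eqK2}), it is the coboundary of some $\alpha\in H^5(T_B,\Q/\Z)$. Restricting (\ref{eqK2}) to $T_B$ shows that the Bockstein of $\alpha$ is the algebraic class $\gamma^*y-y$. By Proposition \ref{proptori}, the classes $\gamma^*\xi$ and $\xi$ have the same restriction to $Q\times\{b\}$ for all $b$.

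The sheaf $\cK/\Z$ is the extension by zero of $\Q/\Z$ from the complement of $T_B$. So $\xi$ induces a flat family of classes $\xi_b\in H^6(Q,T_b;\Q/\Z)$. We have just shown that it descends to $S^\circ$. By Lemma \ref{lemmono} (ii), it is zero. The image of $\xi_b$ in $H^6(Q,\Q/\Z)$ is the reduction of $\lambda$, so $\lambda$ is integral.
\end{proof}

\section{Sums of four squares in function fields}
\label{sec4}

We return to real varieties, and prove Theorem \ref{th3intro} in the form needed in Section \ref{sec2}.

\begin{thm}
\label{th3}
For $1\leq j\leq r$, let $t_j$ be a negative real number, and let $g_j\in\cG(\R)$ have coefficients that are algebraically independent over $\Q(t_j)$. Then $-1$ is not a sum of four squares in the function field of $T:=T_{t_1,g_1}\times\dots\times T_{t_r,g_r}$.
\end{thm}

\subsection{Invariant cycles}

Let $G:=\Gal(\C/\R)$. For a smooth real variety $V$, the group $G$ acts on $H^6(V(\C),\Z(3))$, compatibly with the cycle class map. We apply the notation of Section \ref{sec3} to the real quadric $Q=Q_t$.

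\begin{lem}
\label{lemparity}
Assume that $t<0$. Let $B$ be a geometrically connected real variety that is smooth over $S$. Let $y\in H^6(T_B(\C),\Z(3))$ be the class of an algebraic cycle defined over $\C$. If $y$ is $G$-invariant, then $y|_{T_b}\in\Z h^3$ for all $b\in B(\C)$.
\end{lem}

\begin{proof}
The restriction map of Theorem \ref{thNori} and the K\"unneth decomposition are $G$-equivariant, so $\lambda(y)$ is $G$-invariant. It is integral by Theorem \ref{thint}. The discriminant $t$ of $Q_t$ is not a square, so $G$ exchanges $\Lambda_+$ and $\Lambda_-$. Hence $\lambda(y)\in\Z h^3$. The lemma follows, as $H^6(T_b(\C),\Z)$ is torsion-free.
\end{proof}

\subsection{A parity argument}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $C:=\{z_1^2+\dots+z_5^2=0\}\subset\P^4_\R$. If $-1$ is a sum of four squares in $\R(T)$, there exist a smooth projective variety $\widetilde T$, a birational morphism $\nu:\widetilde T\to T$ and a morphism $\phi:\widetilde T\to C$. Let $[\pt]$ be the class of a point of $C(\C)$ and set
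$$y:=\nu_*\phi^*[\pt]\in H^6(T(\C),\Z(3)).$$
We write $T_j:=T_{t_j,g_j}$, with hyperplane class $h_j$.

\textit{Step 1: the class $y$ is a polynomial in the $h_j$ with integer coefficients.} By the hyperplane theorem, the cohomology of $T_j(\C)$ is torsion-free, and is generated by $1,h_j,h_j^2$ in degrees $\leq4$. By the K\"unneth formula, it suffices to show that the restriction of $y$ to each factor $T_j$ lies in $\Z h_j^3$. Take $j=1$, and write $T=T_1\times T'$.

Set $k:=\Q(t_1)$. Let $R\subset\R$ be a finitely generated $k$-algebra containing the coefficients of $g_1$, over which $T_1$, $T'$ and $\widetilde T$ have smooth projective models with geometrically connected fibers, and over which $\nu$ and $\phi$ are defined. By our hypothesis on $g_1$, the morphism $\Spec(R)\to\cG_k$ is dominant. After localizing $R$, we may assume that it is smooth. The inclusion $R\subset\R$ is a real point of $\Spec(R\otimes_k\R)$. The connected component $B_0$ that contains it is geometrically connected.

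Let $B\to B_0$ be the model of $T'$. It is geometrically connected and smooth over $S$, and $T_B$ is the model of $T$ over $B_0$. The formula $\nu_*\phi^*[\pt]$ defines a class on $T_B(\C)$ that restricts to $y$. This class is algebraic over $\C$, and it is $G$-invariant because $[\pt]$ is. Lemma \ref{lemparity} completes this step.

\textit{Step 2: the class $\omega^6$ vanishes in the \'etale cohomology group $H^6(T,\Z/2)$.} The manifold $C(\C)$ is the Grassmannian of oriented planes in $\R^5$, on which $G$ acts by reversing orientations. The \'etale cohomology of $C$ is thus the cohomology of the Grassmannian of planes in $\R^5$, and $\omega$ is the first Stiefel--Whitney class of the tautological bundle. By Pieri's formula, $\omega^6$ is $5$ times the class of a point. In other words,
\begin{equation}
\label{eqomega}
\omega^6=\tr[\pt]\neq0\quad\textrm{in }H^6(C,\Z/2),
\end{equation}
where $\tr$ is the trace from $\C$ to $\R$. It follows that $\omega^6=\nu_*\phi^*\omega^6=\tr(y)$ on $T$. By Step 1, the reduction of $y$ modulo $2$ comes from $H^6(T,\Z/2)$. Its trace is therefore zero.

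\textit{Step 3: the class $\omega^6$ does not vanish on $T$.} Over $\R(C)$, the Pfister form $\varphi$ is hyperbolic, so $x_1^2+\dots+x_7^2$ has a totally isotropic subspace of dimension $3$. In particular, each $Q_{t_j}$ contains a line over $\R(C)$. Since $d$ is odd, each $T_j$ has a zero-cycle of odd degree over this field. Consequently, $T_{\R(C)}$ has a closed point of odd degree. A suitable model of its residue field is a smooth projective real variety $Z$ with a morphism $Z\to T$ and a generically finite morphism $Z\to C$ of odd degree. By (\ref{eqomega}) and the projection formula, $\omega^6$ is nonzero on $Z$, and hence on $T$. This contradicts Step 2.
\end{proof}

\end{document}
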